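\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=20mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{ass}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\vep}{\varepsilon}
\newcommand{\ml}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\app}{\mathrm{app}}
\newcommand{\I}{\mathrm I}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{The Inviscid Limit of Multidimensional Navier--Stokes Flows with Weak Shocks: Stability through Formation and Development}
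\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a stability estimate for the Navier--Stokes--Fourier system in dimension $d\ge2$ that is uniform in the viscosity $\nu$ and in the shock strength. Its main hypothesis is a pointwise one-sided bound on the gradient, a multidimensional form of Oleinik's condition, which permits weak shocks to form and develop. The estimate has four consequences. Every sufficiently weak, piecewise smooth Euler shock is a limit of Navier--Stokes solutions; for such shocks this removes the spectral hypothesis of Gu\`es, M\'etivier, Williams and Zumbrun. Smooth acoustic wave trains of amplitude $\vep$, without symmetry, are described pointwise through the formation, development and merging of their shocks when $\vep^{2+\omega}\le\nu\le\vep^2$, for some $\omega>0$. Weak planar viscous shocks are asymptotically stable in the whole space. Finally, near a constant state the one-sided condition selects at most one Euler solution. The limit past shock formation for a fixed smooth datum is reduced to the construction of an approximate solution, which is not carried out here.
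\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the limit $\nu\to0$ for the Navier--Stokes--Fourier system on $\R^d$, $d\ge2$:
\begin{equation}\label{NS}
\left\{\begin{aligned}
&\pa_t\rho+\dv(\rho v)=0,\\
&\pa_t(\rho v)+\dv(\rho v\otimes v)+\nabla_xp=\nu\dv\Sigma,\\
&\pa_tE+\dv\bigl((E+p)v\bigr)=\nu\dv(\Sigma v+\mu_3\nabla_x\Theta).
\end{aligned}\right.
\end{equation}
The gas is ideal, so that $p=\rho\Theta$ and $E=\frac12\rho|v|^2+p/(\gamma-1)$ with $\gamma>1$. The stress is $\Sigma=\mu_1(\nabla_xv+\nabla_xv^T)+\mu_2(\dv v)I$. The coefficients are smooth functions of $(\rho,\Theta)$ with $\mu_1,\mu_3>0$ and $\mu_1+\mu_2\ge0$. For $\nu=0$ we obtain the Euler equations, whose smooth solutions steepen and form shocks. A newly formed shock is in general curved, and its strength vanishes along its edge. We look for an estimate that keeps viscous solutions close to flows of this kind on a time interval independent of $\nu$.

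\subsection{Background}
In one space dimension, the inviscid limit for data of small variation was established by Bianchini and Bressan \cite{BB} for artificial viscosity, and by Chen, Kang and Vasseur \cite{CKV} for barotropic Navier--Stokes flows. Goodman and Xin \cite{GX} gave a pointwise description near an existing weak shock. Chaturvedi and Graham \cite{CG} gave one up to the time of shock formation for the Burgers equation, and Anderson, Chaturvedi and Graham \cite{ACG} did so for systems. The starting point of the present work is the paper of Wang, Yang and Zhang \cite{WYZ}. They follow the viscous Burgers solution for a fixed time after the shock is born, and they name the compressible Euler equations as the next problem. Their stability argument, like those of \cite{Go,KM,GX}, estimates the spatial primitive of the error. This device has no direct counterpart in several dimensions.

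For multidimensional Euler flows, shock formation is described in \cite{Ch07,LS,AS}. Shock development was obtained under symmetry in \cite{Yin,BDSV}, and in a restricted form in \cite{Ch19}. Majda \cite{Ma1,Ma2} constructed shock fronts from discontinuous data, and M\'etivier \cite{Me} analyzed their linear stability as the strength tends to zero. The entropy inequality does not single these solutions out, since shock data admit infinitely many entropy solutions \cite{CDK,KKMM}. Relative entropy gives uniqueness for rarefactions \cite{FKV}, but it requires a bound on compression, which fails at a shock.

The viscous theory in several dimensions is largely conditional. Zumbrun \cite{Zu} proved asymptotic stability of planar viscous shocks, and Gu\`es, M\'etivier, Williams and Zumbrun \cite{GMWZ} proved the inviscid limit for curved shocks. Both results assume that an Evans function has no unstable zeros. Freist\"uhler and Szmolyan \cite{FS} verified this for weak shocks with artificial, strictly parabolic viscosity. For \eqref{NS} it has been tested numerically \cite{HLZ}, and we know of no proof. By relative entropy methods, Wang and Wang \cite{WW} proved stability of weak planar barotropic shocks on $\R\times\mathbb T^2$, where the transverse frequencies are discrete. Chen, Cheng, Vasseur and Wang \cite{CCVW} recently obtained uniqueness and stability of a planar two-dimensional shock among inviscid limits. All these works begin with a shock of positive strength.

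Small acoustic waves are expected to form shocks according to a Burgers equation along rays \cite{HK}. Past the shock time this was justified in one dimension by DiPerna and Majda \cite{DM}. The classical justifications for multidimensional systems, such as \cite{Gu}, stop before that time.

Our method combines several older ideas. We estimate the gradient of the solution of the adjoint equation, as Oleinik \cite{Ol} and Tadmor \cite{Ta} did for scalar laws, and LeFloch and Xin \cite{LX} for one-dimensional systems. We use a weight related to those of Goodman \cite{Go} and Alinhac \cite{Al}. We also use the strict convexity of the sound cone, whose importance for weak shocks was identified in \cite{Me}. Energy estimates for differentiated equations at an inviscid shock go back to Blokhin; see \cite{BT}. The new step is a pointwise algebraic inequality, Proposition~\ref{prop:alg}, which makes these ingredients close without any reference to a front or a profile.

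\subsection{Main results}
Let $u=(\rho,\rho v,E)$, let $c=\sqrt{\gamma\Theta}$ be the sound speed, and let $S$ be the specific entropy. We describe a state by its entropy variables $V=\nabla_u(-\rho S)\in\R^{d+2}$. Throughout, $\ml K$ is a compact set of states with $\rho,\Theta>0$, and $\nabla=(\pa_t,\nabla_x)$. A \emph{flow} is any state-valued function of $(t,x)$.

For a state $V$ and a unit vector $n\in\R^d$, put
\begin{equation}\label{Nr}
\lambda=v\cdot n+c,\qquad N(V,n)=(-\lambda,n)\in\R^{1+d}.
\end{equation}
Let $r(V,n)$ be the vector in state space along which $(dp,dv,dS)=(\rho c,n,0)$. A sound wave that travels in the direction $n$ and compresses the gas has gradient $-m\,N\otimes r$ with $m\ge0$. We denote by $\ml C(V)$ the convex cone generated by the matrices $-N(V,n)\otimes r(V,n)$, $|n|=1$. Finally, we set
\[
s=d+2,\qquad \|Z\|_{s,\nu}=\sum_{k\le s}\nu^k\|\nabla_x^kZ\|_{L^2(\R^d)}.
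\]

\begin{definition}\label{def}
A flow $V$ is \emph{$(M,\eta)$-compressive} if
\begin{equation}\label{comp}
\dist\bigl(\nabla V,\ml C(V)\bigr)\le M+\eta|\nabla V|.
\end{equation}
For $V\in BV_{\rm loc}$ this is an inequality between measures, with $V$ equal to the mean of its traces on the jump set. The flow is \emph{$(M,\eta,\nu)$-admissible} if, in addition, it is smooth with bounded derivatives and
\begin{equation}\label{adm}
\nu^k|\nabla^kV|\le\eta\quad(1\le k\le s+2),\qquad \nu|\nabla^2V|\le M+\eta|\nabla V|.
\end{equation}
\end{definition}

For a $C^1$ Euler solution and small $\eta$, condition \eqref{comp} is equivalent, up to constants, to
\begin{equation}\label{Oleinik}
|\curl v|+|\nabla_xS|\le M+\eta|\dv v|,\qquad
\begin{pmatrix}\dv v&\nabla_xp^T/\rho c\\ \nabla_xp/\rho c&\frac12(\nabla_xv+\nabla_xv^T)\end{pmatrix}\le\bigl(M+\eta|\dv v|\bigr)I.
\end{equation}
For a plane flow, the matrix inequality is Oleinik's upper bound on $\pa_xv\pm\pa_xp/\rho c$. Lemmas~\ref{lem:ex} and~\ref{lem:profile} show that steepening sound waves, weak Lax shocks and their viscous profiles are compressive.

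The central result is the following. The \emph{residual} of a flow is the left side of \eqref{NS} minus the right side.

\begin{theorem}[Uniform stability]\label{thm:main}
There is $\eta>0$, depending only on $\ml K$, such that for all $M,T>0$ the following holds with constants $c_0,C$ independent of $\nu\in(0,1]$. Let $V^{\app}:[0,T]\times\R^d\to\ml K$ be $(M,\eta,\nu)$-admissible, with residual $R$. Suppose that
\[
\mf e:=\|V_{\rm in}-V^{\app}(0)\|_{s,\nu}+\sup_{0\le t\le T}\|R(t)\|_{s,\nu}\le c_0\nu^{2+d/2}.
\]
Then \eqref{NS} has a solution $V^{(\nu)}\in V^{\app}+C([0,T];H^s)$ with data $V_{\rm in}$, and for $0\le t\le T$,
\begin{equation}\label{mainest}
\|V^{(\nu)}-V^{\app}\|_{s,\nu}\le C\nu^{-1}\mf e,\qquad \|V^{(\nu)}-V^{\app}\|_{L^\infty}\le C\nu^{-1-d/2}\mf e.
\end{equation}
\end{theorem}

The underlying linear estimate, Proposition~\ref{prop:adj}, loses no power of $\nu$. A direct energy estimate around a shock loses a factor $e^{C/\nu}$.

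We first apply the theorem to developed shocks. Write $x=(x_1,y)$.

\begin{ass}\label{ass:shock}
The flow $V^{(0)}:[-T,T]\times\R^d\to\ml K$ is a weak Euler solution with a single Lax shock $x_1=\psi(t,y)$, which the gas enters from the side $x_1>\psi$. There is a planar shock with speed $\mf s$ and states $V_\infty^-\ne V_\infty^+$ such that $\psi-\mf st\in H^\infty$ and $V^{(0)}(t,\xi+\psi,y)-V^\pm_\infty\in H^\infty(\{\pm\xi>0\})$.
\end{ass}

Such solutions are constructed in \cite{Ma2}. Let $V^\pm(t,y)$ be the traces on the shock, and let $P_0(t,y,\cdot)$ be the viscous profile joining them (see Section~\ref{sec:curved}).

\begin{theorem}[Curved shocks]\label{thm:curved}
There is $\delta_0>0$, depending only on $\ml K$, with the following property. Suppose that Assumption~\ref{ass:shock} holds and $0<|V^+-V^-|\le\delta_0$. Then there is a bounded function $\psi_1(t,y)$ such that, for all small $\nu$, \eqref{NS} has a classical solution on $[0,T]\times\R^d$ satisfying
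\begin{equation}\label{curvedest}
\Bigl|V^{(\nu)}-V^{(0)}-\Bigl[P_0\Bigl(t,y,\frac{x_1-\psi}{\nu}-\psi_1\Bigr)-V^\pm\Bigr]\Bigr|\le C\nu\qquad\text{for }\pm(x_1-\psi)>0.
\end{equation}
In particular, $|V^{(\nu)}-V^{(0)}|\le C\nu+Ce^{-|x_1-\psi|/(C\nu)}$.
\end{theorem}

The next application starts from smooth data and passes through shock formation.

\begin{ass}\label{ass:wave}
\leavevmode
\begin{enumerate}
\item[(H1)] $\bar V$ is a smooth Euler solution on $[0,T]\times\R^d$, constant outside a compact set.
\item[(H2)] On a relatively open set $\Omega\subset[0,T]\times\R^d$, the smooth phase $\phi$ satisfies $\nabla_x\phi\ne0$ and $\pa_t\phi+\bar v\cdot\nabla_x\phi+\bar c|\nabla_x\phi|=0$. We put $n=\nabla_x\phi/|\nabla_x\phi|$, $\bar r=r(\bar V,n)$ and $X=\pa_t+(\bar v+\bar cn)\cdot\nabla_x$.
\item[(H3)] $\sigma_{\rm in}(x,\theta)\in C_c^\infty(\R^d\times\mathbb T)$ has mean zero in $\theta$. The integral curves of $X$ issuing from its $x$-support, called rays, stay in $\Omega$ for $0\le t\le T$.
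\end{enumerate}
\end{ass}

Let $\sigma^\kappa(t,x,\theta)$ solve the viscous Burgers equation along the rays,
\begin{equation}\label{Burgers}
X\sigma+b_0\sigma+b_1\sigma\pa_\theta\sigma=\kappa b_2\pa_\theta^2\sigma,\qquad\sigma|_{t=0}=\sigma_{\rm in}.
\end{equation}
The coefficients depend on $(t,x)$ and are given in \eqref{coef}; $b_1$ and $b_2$ are positive.

\begin{theorem}[Shock formation and development]\label{thm:wave}
There is $\omega>0$, depending only on $d$, with the following property. Suppose that Assumption~\ref{ass:wave} holds, that $\vep$ is sufficiently small, and that $\nu=\kappa\vep^2$ with $\vep^\omega\le\kappa\le1$. Then \eqref{NS} has a classical solution on $[0,T]\times\R^d$ such that
\begin{equation}\label{waveest}
\bigl|V^{(\nu)}-\bar V-\vep\,\sigma^\kappa(t,x,\phi/\vep)\,\bar r\bigr|\le C\vep^{3/2}.
\end{equation}
Its data are $\bar V+\vep\sigma_{\rm in}(x,\phi/\vep)\bar r+\vep^2W(x,\phi/\vep)$, where each derivative of $W$ is bounded independently of $\vep$ and $\kappa$.
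\end{theorem}

As $\kappa\to0$, the profile $\sigma^\kappa$ converges on each ray to the entropy solution of \eqref{Burgers} with $\kappa=0$. The time $T$ is unrelated to the breaking time of that solution. Its shocks may form degenerately and may merge. The error in \eqref{waveest} is small compared with the amplitude $\vep$ even inside the shock layers.

We also obtain a result for all time, and a uniqueness theorem.

\begin{theorem}[Planar shocks]\label{thm:planar}
There are $\delta_0,c_0,C>0$, depending only on $\ml K$, with the following property. Let $\nu=1$, and let $P(x_1-\mf st)$ be a viscous shock with end states in $\ml K$ and strength at most $\delta_0$. Write $w=u-u(P)$. If $\mf e:=\|w(0)\|_{H^s}+\|w(0)\|_{\dot H^{-1}}\le c_0$, then the solution of \eqref{NS} is global, and
\[
\sup_{t\ge0}\|w(t)\|_{H^s}^2+\int_0^\infty\|w(t)\|_{H^s}^2\,dt\le C\mf e^2,\qquad\lim_{t\to\infty}\|w(t)\|_{H^s}=0.
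\]
\end{theorem}

For $d\ge3$ this covers all small perturbations in $L^1\cap H^s$. For $d=2$, an integrable function in $\dot H^{-1}$ has zero mass.

\begin{theorem}[Uniqueness and selection]\label{thm:uniq}
For each constant state $\bar V$ there are $\eta,C>0$ with the following property. Let $V,V'$ be $(M,\eta)$-compressive solutions of \eqref{NS} on $[0,T)\times\R^d$, with viscosities $\nu,\nu'\ge0$ and with values within $\eta$ of $\bar V$. Inviscid solutions are understood as weak solutions in $BV_{\rm loc}\cap C_tL^1_{\rm loc}$, and viscous ones as solutions in $\bar V+C_tH^s$. Then
\begin{equation}\label{uniqest}
\begin{aligned}
\|u(t)-u'(t)\|_{\dot H^{-1}}\le Ce^{CMt}\Bigl(&\|u(0)-u'(0)\|_{\dot H^{-1}}\\
&+\sqrt{\nu t}\,\|u(0)-\bar u\|_{L^2}+\sqrt{\nu't}\,\|u'(0)-\bar u\|_{L^2}\Bigr),
\end{aligned}
\end{equation}
where a term with zero viscosity is omitted. In particular:
\begin{enumerate}
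\item[(i)] There is at most one such Euler solution with given data.
\item[(ii)] If the viscous solutions with fixed data satisfy these hypotheses uniformly in $\nu$, they converge in $\dot H^{-1}$, at rate $\sqrt\nu$, to an entropy solution of the Euler equations.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) assumes nothing about the number, position or smoothness of the shocks. Its proof is local in a backward cone. It therefore applies near a point of shock formation, where the oscillation is small. Vortex sheets and contact discontinuities are not compressive.
\end{remark}

\begin{remark}
We do not prove the full multidimensional analogue of \cite{WYZ}, in which one smooth datum is fixed and $\nu\to0$. In Theorem~\ref{thm:curved} the Euler flow is fixed, but the shock is present from the start. In Theorem~\ref{thm:wave} the shocks form from smooth data, but the amplitude is tied to the viscosity. In both theorems the viscous data are prepared, as in \cite{GX,GMWZ}, and may be perturbed by $c_0\nu^{2+d/2}/2$ in $\|\cdot\|_{s,\nu}$. Theorem~\ref{thm:main} reduces the remaining problem to the construction of an admissible approximate solution of that accuracy.
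\end{remark}

\section{Proof Overview}
\subsection{The adjoint equation}
Consider first the linearized Burgers equation $\pa_tw+\pa_x(Uw)=\nu\pa_x^2w$. Its $L^2$ energy grows at the rate $-\pa_xU$, which is of order $1/\nu$ in a shock layer. Now let $g$ solve the adjoint equation $\pa_tg+U\pa_xg+\nu\pa_x^2g=0$, and put $G=\pa_xg$. Then
\[
\frac{d}{dt}\int G^2=\int(-\pa_xU)G^2+2\nu\int|\pa_xG|^2.
\]
The adjoint equation is solved backward in time, so compression has the good sign. This estimate is dual to the one for the primitive of $w$. Unlike the primitive, the gradient of $g$ makes sense in any dimension.

\subsection{The multidimensional estimate}
For \eqref{NS}, the space-time gradient $G=\nabla g$ is a matrix. At a compression $\nabla V=-m\,N\otimes r$, its energy identity contains an indefinite term of size $m|G|^2$. We control it in three steps.

First, we weight the energy by $e^{Ap}$, with $A$ a large constant. The pressure rises across every compression, and $\lambda$ is the largest characteristic speed. The weight therefore produces a positive term that controls, in every derivative of $g$, all components except the one along $r$.

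Second, the adjoint equation is a linear constraint on $G$, up to viscous terms. If all derivatives of $g$ are parallel to $r$, this constraint forces $G$ to be a multiple of $N\otimes r$, because the polarization of a sound wave determines its direction. This step is the reason for including $\pa_tg$ in $G$.

Third, on the line spanned by $N\otimes r$, the quadratic term has the same good sign as for Burgers.

Section~3 turns these steps into a pointwise inequality. The inequality is linear in $\nabla V$, so it extends to sums of compressions in different directions. The viscous errors carry the small factor $\nu|\nabla V|$, which for a shock is the square of its strength.

\subsection{The nonlinear problem}
By duality, the adjoint estimate controls the error in a negative Sobolev norm. Frequencies above $1/\nu$ are damped by the viscosity. Together these facts prove Theorem~\ref{thm:main} in Section~4. Section~5 treats planar and curved shocks, Section~6 treats wave trains, and Section~7 proves uniqueness.

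\section{Structure of Compressive Flows}
Section~3.1 puts \eqref{NS} in symmetric form, Section~3.2 gives the basic examples of compressive flows, and Section~3.3 proves the algebraic inequality. Repeated Greek indices are summed from $0$ to $d$, with $\pa_0=\pa_t$, and repeated indices $i,j$ from $1$ to $d$. Constants may depend on $\ml K$ and on the coefficients of \eqref{NS}.

\subsection{Entropy variables}
We split $V=(V^\I,V^\II)$, where $V^\I$ is a scalar and $V^\II=(v/\Theta,-1/\Theta)$. We use the same splitting for all vectors in $\R^{d+2}$. It is classical \cite{KS} that \eqref{NS} reads
\begin{equation}\label{sym}
\pa_\alpha F^\alpha(V)=\nu\,\pa_i\bigl(B^{ij}(V)\pa_jV\bigr),\qquad F^0(V)=u.
\end{equation}
The matrices $H^\alpha=dF^\alpha$ are symmetric and $H^0>0$. The first row and column of $B^{ij}$ vanish, $(B^{ij})^T=B^{ji}$, and
\[
\pa_iV\cdot B^{ij}\pa_jV=\Theta^{-1}\,\Sigma:\nabla_xv+\mu_3\Theta^{-2}|\nabla_x\Theta|^2.
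\]
On gradients of rank one, this quadratic form agrees with
\[
\Theta^{-1}\bigl(\mu_1|\nabla_xv|^2+(\mu_1+\mu_2)(\dv v)^2\bigr)+\mu_3\Theta^{-2}|\nabla_x\Theta|^2.
\]
Let $\tilde B^{ij}$ be the matrices of the latter form. Their first row and column vanish too, and
\begin{equation}\label{Btilde}
\tilde B^{ij}\pa_i\pa_j=B^{ij}\pa_i\pa_j,\qquad \zeta_i\cdot\tilde B^{ij}\zeta_j\ge c_0\sum_i|\zeta_i^\II|^2.
\end{equation}

The characteristic speeds in the direction $n$ are $v\cdot n$ and $v\cdot n\pm c$. The largest one, $\lambda$, is simple and has eigenvector $r$. Hence
\begin{equation}\label{P1}
-N_\alpha H^\alpha=\lambda H^0-n_jH^j\ge0,\qquad\ker(N_\alpha H^\alpha)=\R r.
\end{equation}
Differentiate the identity $(n_jH^j-\lambda H^0)r=0$ in the direction $r$, with $n$ fixed, and pair it with $r$. This gives
\begin{equation}\label{P2}
r\cdot N_\alpha\,dH^\alpha[r]\,r=d\lambda[r]\;r\cdot H^0r=\tfrac{\gamma+1}2\,r\cdot H^0r>0.
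\end{equation}
Finally, for $\zeta=(\zeta_0,\zeta')\in\R^{1+d}$,
\begin{equation}\label{P3}
\zeta_\alpha H^\alpha r=0\quad\Longrightarrow\quad\zeta\in\R N.
\end{equation}
Indeed, the hypothesis says that a plane wave with covector $\zeta$ and polarization $r$ solves the linearized Euler equations. The velocity equation reads $(\zeta_0+v\cdot\zeta')n+c\zeta'=0$. So $\zeta'=an$ and $\zeta_0=-a\lambda$ for some $a$.

\subsection{Examples}
Let $\ell_V(\Xi)$ be the value of $-\dv v$ for a flow with state $V$ and gradient $\Xi$. This linear functional equals $1$ on each generator $-N\otimes r$. Therefore $\ml C(V)$ is closed, and for $\Xi=-\sum_km_k\,N(V,n_k)\otimes r(V,n_k)$ with $m_k\ge0$,
\begin{equation}\label{mass}
C^{-1}|\Xi|\le\ell_V(\Xi)=\sum_km_k\le C|\Xi|.
\end{equation}
The projection onto a closed convex cone does not increase the norm. It follows that, for every matrix $\Xi$,
\begin{equation}\label{freeze}
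\dist(\Xi,\ml C(V'))\le\dist(\Xi,\ml C(V))+C|V-V'|\,|\Xi|.
\end{equation}

\begin{lemma}\label{lem:ex}
Let $V$ be an Euler solution with values in $\ml K$.
\begin{enumerate}
\item[(i)] Where $V$ is $C^1$, and for small $\eta$, each of \eqref{comp} and \eqref{Oleinik} implies the other with $(CM,C\eta)$ in place of $(M,\eta)$.
\item[(ii)] Suppose that $V$ is $C^1$ near a point, and that at this point $\dv v\le M$. Suppose also that, for some $n$, the derivatives of $V$ along unit vectors orthogonal to $N(V,n)$ are bounded by $M$. Then \eqref{comp} holds there with $(CM,0)$.
\item[(iii)] On a Lax shock of small strength $\delta$, \eqref{comp} holds with $\eta=C\delta$.
\end{enumerate}
\end{lemma}

The hypothesis of (ii) is the familiar picture of shock formation: derivatives along the acoustic characteristics stay bounded while $\dv v\to-\infty$.

\begin{proof}
(i) Let $\mathsf O$ be the matrix in \eqref{Oleinik}. On a generator, $\curl v=0$, $\nabla_xS=0$ and $\mathsf O=-(1,n)\otimes(1,n)$. Together with \eqref{mass}, this shows that \eqref{comp} implies \eqref{Oleinik}.

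Conversely, put $a=M+\eta|\dv v|$ and write $\mathsf O-a\diag(d,I)=-YY^T$. The upper left entry of this matrix equals the trace of its lower block, so $Y^T\diag(1,-I)Y$ is traceless. After multiplying $Y$ on the right by an orthogonal matrix, we may assume that this traceless matrix has zero diagonal. Each column of $Y$ is then a multiple of some $(1,n)$ with $|n|=1$. Thus $\nabla_xV$ is within $Ca$ of the spatial part of an element of $\ml C(V)$. Both that element and $\nabla V$ satisfy $H^\alpha\Xi_\alpha=0$, which determines their time components.

(ii) We have $\nabla V=N\otimes Y+O(M)$ for some vector $Y$. The equations give $N_\alpha H^\alpha Y=O(M)$, so $Y=-mr+O(M)$ by \eqref{P1}. Here $m=-\dv v+O(M)\ge-CM$.

(iii) Let $n$ point upstream. By Lax's description of the shock curve, the speed is $\mf s=\lambda+O(\delta)$, and $V^+-V^-=-m(r+O(\delta))$ with $m>0$. The density of $\nabla V$ on the shock is a positive multiple of $(-\mf s,n)\otimes(V^+-V^-)$.
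\end{proof}

We will use the following known facts about viscous profiles \cite{Gi,Pe,KM}. They hold because a weak profile lies on a one-dimensional center manifold tangent to $r$.

\begin{lemma}\label{lem:profile}
A Lax shock with states in $\ml K$, upstream normal $n$, speed $\mf s$ and small strength $\delta>0$ has a profile $P(x\cdot n-\mf st)$ solving \eqref{NS} with $\nu=1$. It is unique up to translation, tends exponentially to its end states, and depends smoothly on the shock once $p(P(0))$ is fixed at the mean of the end pressures. Moreover,
\[
P'=-m\bigl(r(P,n)+O(\delta)\bigr),\qquad 0<m\le C\delta^2,\qquad|P^{(k)}|\le C_k\delta m\quad(k\ge2).
\]
In particular, the travelling wave is $(0,C\delta,1)$-admissible.
\end{lemma}

\subsection{The algebraic inequality}
For matrices $\Xi=(\Xi_\alpha)$ and $G=(G_\alpha)$, with $\Xi_\alpha,G_\alpha\in\R^{d+2}$, define
\begin{equation}\label{Q}
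Q(V,\Xi;G)=A\,dp[\Xi_\alpha]\;G_\beta\cdot H^\alpha G_\beta+G_\beta\cdot dH^\alpha[\Xi_\alpha]G_\beta-2\,G_\beta\cdot dH^\alpha[\Xi_\beta]G_\alpha.
\end{equation}

\begin{prop}\label{prop:alg}
There are $A,c_0,\eta_0,C>0$, depending only on $\ml K$, with the following property. If $V\in\ml K$ and $\dist(\Xi,\ml C(V))\le M+\eta_0|\Xi|$, then for all $G$,
\begin{equation}\label{alg}
Q(V,\Xi;G)\ge\bigl(c_0|\Xi|-CM\bigr)|G|^2-C|\Xi|\,|H^\alpha G_\alpha|^2.
\end{equation}
\end{prop}

\begin{proof}
First let $\Xi=-N\otimes r$. Since $dp[r]=\rho c$, we have $Q+A|H^\alpha G_\alpha|^2=AQ_1+Q_0$, where
\begin{align*}
Q_1(G)&=-\rho c\;G_\beta\cdot N_\alpha H^\alpha G_\beta+|H^\alpha G_\alpha|^2,\\
Q_0(G)&=-G_\beta\cdot N_\alpha dH^\alpha[r]G_\beta+2N_\beta G_\beta\cdot dH^\alpha[r]G_\alpha.
\end{align*}
By \eqref{P1}, $Q_1\ge0$. If $Q_1(G)=0$, then $G_\beta=\zeta_\beta r$ for some $\zeta$, and $\zeta_\alpha H^\alpha r=0$. By \eqref{P3}, $G$ is a multiple of $N\otimes r$. By \eqref{P2},
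\[
Q_0(N\otimes r)=(-1+2)\,|N|^2\;r\cdot N_\alpha dH^\alpha[r]\,r>0.
\]
Thus, on the compact set $\{V\in\ml K,\ |n|=1,\ |G|=1\}$, the function $Q_0$ is positive wherever $Q_1$ vanishes. For large $A$, the sum $AQ_1+Q_0$ has a positive minimum $c_1$ on this set. We fix such an $A$, and obtain
\[
Q(V,-N\otimes r;G)\ge c_1|G|^2-A|H^\alpha G_\alpha|^2.
\]

The form $Q$ is linear in $\Xi$. By \eqref{mass}, \eqref{alg} holds with $M=0$ for all $\Xi\in\ml C(V)$. For general $\Xi$, apply this to its projection onto $\ml C(V)$. The error is at most $C(M+\eta_0|\Xi|)|G|^2$, which is acceptable when $\eta_0$ is small.
\end{proof}

\section{Uniform Stability}
Section~4.1 proves the adjoint estimate, and Section~4.2 treats high frequencies. Section~4.3 combines them to prove Theorem~\ref{thm:main}.

\subsection{The adjoint estimate}
The linearization of \eqref{sym} at a smooth flow $V$ is
\[
\ml LZ=\pa_\alpha(H^\alpha Z)-\nu\,\pa_i\bigl(B^{ij}\pa_jZ+dB^{ij}[Z]\,\pa_jV\bigr).
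\]
Its formal adjoint is $-\ml P$, where by \eqref{Btilde}
\begin{equation}\label{P}
\ml Pg=H^\alpha\pa_\alpha g+\nu\tilde B^{ij}\pa_i\pa_jg+\nu\,\Gamma^j\pa_jg^\II.
\end{equation}
The matrices $\Gamma^j$ are smooth in $V$ and linear in $\nabla_xV$. Only $g^\II$ occurs in the viscous terms, because the mass equation has none. The equation $\ml Pg=H^0h$ is symmetric hyperbolic--parabolic backward in time. It has an $H^\infty$ solution for final data and sources in $H^\infty$; see \cite{Ka}. For such a solution we put
\[
G_0=\pa_tg-h,\qquad G_j=\pa_jg,
\]
and
\[
\ml E=\int e^{Ap}\,G_\beta\cdot H^0G_\beta\,dx,\qquad\ml D=\int\bigl(|\nabla V||G|^2+\nu|\nabla_xG^\II|^2\bigr)\,dx.
\]
The energy $\ml E$ is comparable to $\|G\|_{L^2}^2$.

\begin{prop}\label{prop:adj}
Let $V$ take values in $\ml K$ and be $(M,\eta,\nu)$-admissible, with $\eta$ small depending only on $\ml K$. Then
\begin{equation}\label{adj}
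\frac{d\ml E}{dt}\ge c_0\ml D-CM\ml E+2\int e^{Ap}\,G_\beta\cdot J_\beta\,dx,
\end{equation}
where $J_j=H^0\pa_jh$ and $J_0=-H^j\pa_jh-\nu\tilde B^{ij}\pa_i\pa_jh-\nu\Gamma^j\pa_jh^\II$. In particular, if $h=0$ and $t\le t_1$, then
\begin{equation}\label{adj2}
\|\nabla g(t)\|_{L^2}\le Ce^{CM(t_1-t)}\bigl(\|\nabla_xg(t_1)\|_{L^2}+\nu\|\nabla_x^2g(t_1)\|_{L^2}\bigr).
\end{equation}
\end{prop}

\begin{proof}
The equation for $g$ reads
\begin{equation}\label{constraint}
H^\alpha G_\alpha+\nu\tilde B^{ij}\pa_iG_j+\nu\Gamma^jG_j^\II=0.
\end{equation}
Hence $|H^\alpha G_\alpha|\le C\nu|\nabla_xG^\II|+C\eta|G|$. Since $\nu|\nabla V|\le\eta$, we get
\begin{equation}\label{small}
\int|\nabla V|\,|H^\alpha G_\alpha|^2\,dx\le C\eta\ml D.
\end{equation}

Apply $\pa_\beta$ to \eqref{constraint}, and use $\pa_iG_j=\pa_jG_i$ and $\pa_tG_j=\pa_jG_0+\pa_jh$. This gives
\begin{equation}\label{Geq}
H^\alpha\pa_\alpha G_\beta+(\pa_\beta H^\alpha)G_\alpha+\nu\,\pa_i(\tilde B^{ij}\pa_jG_\beta)=J_\beta+I_\beta.
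\end{equation}
Here $I_\beta$ collects the terms containing $\Gamma^j$ or a derivative of $\tilde B^{ij}$. By \eqref{adm},
\begin{equation}\label{Ibound}
\begin{aligned}
|I_\beta|&\le C\nu|\nabla V||\nabla_xG^\II|+C\nu\bigl(|\nabla V|^2+|\nabla^2V|\bigr)|G|\\
&\le C\nu|\nabla V||\nabla_xG^\II|+C\bigl(M+\eta|\nabla V|\bigr)|G|.
\end{aligned}
\end{equation}

We now integrate $\pa_\alpha(e^{Ap}G_\beta\cdot H^\alpha G_\beta)$ over $\R^d$ and insert \eqref{Geq}:
\[
\frac{d\ml E}{dt}=\int e^{Ap}Q(V,\nabla V;G)+2\nu\int\pa_i(e^{Ap}G_\beta)\cdot\tilde B^{ij}\pa_jG_\beta+2\int e^{Ap}G_\beta\cdot(J_\beta+I_\beta).
\]
By Proposition~\ref{prop:alg} and \eqref{small}, the first integral is at least
\[
c_0\int|\nabla V||G|^2-CM\ml E-C\eta\ml D.
\]
By \eqref{Btilde}, the second is at least $c_0\nu\|\nabla_xG^\II\|_{L^2}^2$, up to the term in which $\pa_i$ falls on the weight. That term and the contribution of $I_\beta$ are bounded by
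\[
C\int\nu|\nabla V||G||\nabla_xG^\II|+CM\ml E+C\eta\ml D\le C\sqrt\eta\,\ml D+CM\ml E.
\]
This proves \eqref{adj} for small $\eta$. For \eqref{adj2}, apply Gr\"onwall's inequality backward in time, and estimate $G_0(t_1)$ by \eqref{constraint}.
\end{proof}

\subsection{Damping of high frequencies}
Let $V^{\app}$ be a flow with residual $R$, and let $V=V^{\app}+Z$ solve \eqref{NS}. Put
\[
w=F^0(V)-F^0(V^{\app}).
\]
The next lemma is a damping estimate of the kind used in \cite{Zu}. It is proved by the energy method of Matsumura and Nishida \cite{MN}. In this subsection $\nu=1$ and $\|\cdot\|_k$ is the $H^k$ norm.

\begin{lemma}\label{lem:damp}
Suppose that $V^{\app}$ takes values in $\ml K$, that $|\nabla^kV^{\app}|\le\eta$ for $1\le k\le s+2$, and that $\|Z\|_s+\|R\|_s\le\eta$. If $\eta$ is small, there is a functional $\ml F$ comparable to $\|Z\|_s^2$ such that
\begin{equation}\label{damp}
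\frac{d\ml F}{dt}+c_0\ml F\le C\bigl(\|w\|_{-2}^2+\|R\|_s^2\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $Y=(\dot\rho,\dot v,\dot\Theta)$ be the difference of the primitive variables. The $H^k$ norms of $Y$, $Z$ and $w$ are comparable for $0\le k\le s$. Write $D_t=\pa_t+v\cdot\nabla_x$. With all coefficients evaluated at the exact solution,
\begin{align*}
D_t\dot\rho+\rho\dv\dot v&=f_1,\\
D_t\dot v+\frac\Theta\rho\nabla_x\dot\rho+\nabla_x\dot\Theta-\frac{\mu_1}\rho\Delta\dot v-\frac{\mu_1+\mu_2}\rho\nabla_x\dv\dot v&=f_2,\\
D_t\dot\Theta+(\gamma-1)\Theta\dv\dot v-\frac{(\gamma-1)\mu_3}\rho\Delta\dot\Theta&=f_3.
\end{align*}
Apart from the residual, each term on the right is a product of $Y$ or $\nabla_xY$ with a derivative of $V^{\app}$ or with $\nabla_xY$. No derivative of $Y$ occurs in $f_1$. Hence
\[
\|f_1\|_s+\|(f_2,f_3)\|_{s-1}\le C\eta\|Y\|_s+C\|R\|_s.
\]
Since $s>d/2+2$, the first derivatives of the coefficients in $t$ and $x$ are $O(\eta)$.

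Set $\mf r=\eta\|Y\|_s^2+\|R\|_s\|Y\|_s+\|R\|_s^2$. Apply $\pa_x^a$ with $|a|\le s$, and use the symmetrizer $\diag\bigl(\Theta/\rho,\rho,\rho/((\gamma-1)\Theta)\bigr)$. By the Moser inequalities, the commutators are bounded in $L^2$ by $C\eta(\|Y\|_s+\|\nabla_x(\dot v,\dot\Theta)\|_s)$. At top order we move one derivative off $f_2$ and $f_3$. We obtain a functional $\ml F_0$, comparable to $\|Y\|_s^2$, such that
\[
\frac{d\ml F_0}{dt}+c_0\|\nabla_x(\dot v,\dot\Theta)\|_s^2\le C\mf r.
\]

Next let $\ml F_1=\sum_{|a|\le s-1}\int\pa_x^a\dot v\cdot\nabla_x\pa_x^a\dot\rho$. Its derivative is
\[
\sum_{|a|\le s-1}\int\bigl(\pa_x^a\pa_t\dot v\cdot\nabla_x\pa_x^a\dot\rho-\dv\pa_x^a\dot v\;\pa_x^a\pa_t\dot\rho\bigr).
\]
The first two equations therefore give
\[
\frac{d\ml F_1}{dt}+c_0\|\nabla_x\dot\rho\|_{s-1}^2\le C\|\nabla_x(\dot v,\dot\Theta)\|_s^2+C\mf r.
\]
Let $\ml F$ be $\ml F_0$ plus a small multiple of $\ml F_1$. Then $\ml F'+c_0\|\nabla_xY\|_{s-1}^2\le C\mf r$.

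Finally, interpolation gives $\|Y\|_0\le C\|w\|_0\le C\|Y\|_1^{2/3}\|w\|_{-2}^{1/3}$. Hence $\|Y\|_s\le C(\|\nabla_xY\|_{s-1}+\|w\|_{-2})$, and \eqref{damp} follows for small $\eta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
The local theory of \cite{Ka} applies to $H^s$ perturbations of $V^{\app}$. The solution can be continued as long as $\|Z\|_{H^s}$ stays bounded and $V$ stays in a compact set of states. So it suffices to prove \eqref{mainest} a priori. Put
\[
\mf z(t)=\sup_{t'\le t}\|Z(t')\|_{s,\nu},
\]
and work on an interval where $\nu^{-d/2}\mf z$ is small. The Sobolev inequality at scale $\nu$ gives $\|Z\|_{L^\infty}\le C\nu^{-d/2}\mf z$.

Let $\ml L$ and $\ml P$ be taken at $V^{\app}$. Set $\tilde Z=H^0(V^{\app})^{-1}w$, so that $\tilde Z=Z+O(|Z|^2)$. The time derivative in \eqref{sym} is exactly linear in $\tilde Z$. Taylor's formula and \eqref{adm} therefore give
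\begin{equation}\label{Neq}
\ml L\tilde Z=-R+\pa_j\ml N^j,\qquad|\ml N^j|\le C|Z|\bigl(|Z|+\nu|\nabla_xZ|\bigr).
\end{equation}
If $\ml Pg=H^0h$, it follows that
\begin{equation}\label{dual}
\frac d{dt}\langle w,g\rangle=\langle w,h\rangle-\langle R,g\rangle-\langle\ml N^j,\pa_jg\rangle.
\end{equation}

Take $h=0$, and prescribe $g(t_1)$ with $\|g(t_1)\|_{H^1}+\nu\|g(t_1)\|_{H^2}\le1$. Estimate \eqref{adj2} bounds $\pa_tg$ as well as $\nabla_xg$, so $\|g(t)\|_{H^1}\le C$ on $[0,t_1]$. From now on $C$ may depend on $M$ and $T$. By \eqref{Neq} and \eqref{dual},
\[
|\langle w(t_1),g(t_1)\rangle|\le C\bigl(\mf e+\nu^{-d/2}\mf z(t_1)^2\bigr).
\]
Since $\|g\|_{H^1}+\nu\|g\|_{H^2}\le C\nu^{-1}\|(1-\nu^2\Delta)g\|_{L^2}$, we conclude that
\begin{equation}\label{low}
\|(1-\nu^2\Delta)^{-1}w(t_1)\|_{L^2}\le C\nu^{-1}\bigl(\mf e+\nu^{-d/2}\mf z(t_1)^2\bigr).
\end{equation}

In the variables $(t,x)/\nu$, the viscosity is $1$ and the residual is $\nu R$. Lemma~\ref{lem:damp} applies in these variables. Integrating \eqref{damp} and scaling back gives
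\[
\mf z(t_1)\le C\mf e+C\sup_{t\le t_1}\|(1-\nu^2\Delta)^{-1}w(t)\|_{L^2}.
\]
Together with \eqref{low}, this yields $\mf z\le C_1\nu^{-1}(\mf e+\nu^{-d/2}\mf z^2)$. If $\mf e\le c_0\nu^{2+d/2}$ with $c_0$ small, continuity in time gives $\mf z\le2C_1\nu^{-1}\mf e$ on $[0,T]$. In particular $\nu^{-d/2}\mf z\le2C_1c_0\nu$ remains small. \qed

\section{Developed Shocks}
Section~5.1 makes the adjoint estimate uniform in time around a planar profile. Section~5.2 constructs an admissible approximate solution around a curved shock.

\subsection{Proof of Theorem~\ref{thm:planar}}
Take $V^{\app}=P(x_1-\mf st)$ and $\nu=1$. Then $R=0$, and by Lemma~\ref{lem:profile} the flow is admissible with $M=0$.

\begin{lemma}\label{lem:global}
Let $h\in C_c^\infty((0,T)\times\R^d)$, and let $\ml Pg=H^0h$ with $g(T)=0$. Then, with $C$ independent of $T$ and of the strength,
\[
\sup_{0\le t\le T}\|\nabla_xg(t)\|_{L^2}\le C\|h\|_{L^2(0,T;H^2)}.
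\]
\end{lemma}

\begin{proof}
The last integral in \eqref{adj} is a sum of terms $\int G_\beta\cdot a\,\pa_j\tilde h$. Here $\tilde h$ is $h$ or a first spatial derivative of $h$, the matrix $a$ is bounded, and $|\nabla_xa|\le C|\nabla V^{\app}|$. One integration by parts gives
\begin{equation}\label{g1}
\frac{d\ml E}{dt}\ge c_0\ml D-C\bigl(\ml D^{1/2}+\|\nabla_xG^\I\|_{H^{-1}}\bigr)\|h\|_{H^2}.
\end{equation}

To control $\nabla_xG^\I$, multiply \eqref{Geq} by $(H^0)^{-1}$. The matrix $(H^0)^{-1}H^j$ is the transpose of $\pa F^j/\pa u$. The mass flux is the momentum, so the first column of this matrix is the unit vector in the $j$th momentum slot. Let $G^{\rm m}_\beta\in\R^d$ denote the momentum components of $G_\beta$. By \eqref{Ibound},
\[
\|\pa_tG_\beta^\I\|_{H^{-1}}+\|\pa_tG^{\rm m}_\beta+\nabla_xG_\beta^\I\|_{H^{-1}}\le C\bigl(\ml D^{1/2}+\|h\|_{H^2}\bigr).
\]
Put $\ml J=-\langle G_\beta^{\rm m},\nabla_xG_\beta^\I\rangle_{H^{-1}}$. Then $|\ml J|\le C\ml E$, and
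\begin{equation}\label{g2}
\begin{aligned}
\frac{d\ml J}{dt}&=-\langle\pa_tG_\beta^{\rm m},\nabla_xG_\beta^\I\rangle_{H^{-1}}+\langle\dv G_\beta^{\rm m},\pa_tG_\beta^\I\rangle_{H^{-1}}\\
&\ge\tfrac12\|\nabla_xG^\I\|_{H^{-1}}^2-C\bigl(\ml D+\|h\|_{H^2}^2\bigr).
\end{aligned}
\end{equation}
For a small constant $c_1$, \eqref{g1} and \eqref{g2} give $(\ml E+c_1\ml J)'\ge-C\|h\|_{H^2}^2$. The functional $\ml E+c_1\ml J$ is comparable to $\|G\|_{L^2}^2$ and vanishes at $t=T$. Integrating from $t$ to $T$ proves the lemma.
\end{proof}

Suppose that $\|Z\|_{H^s}\le\eta$ on $[0,T]$. Integrate \eqref{dual} with $g$ as in the lemma, and use $\|\ml N^j\|_{L^2}\le C\|Z\|_{H^s}^2$. Taking the supremum over $h$ gives
\[
\|w\|_{L^2(0,T;H^{-2})}\le C\|w(0)\|_{\dot H^{-1}}+C\int_0^T\|Z\|_{H^s}^2\,dt.
\]
Let $\mf z(T)^2=\sup_{t\le T}\|Z\|_{H^s}^2+\int_0^T\|Z\|_{H^s}^2\,dt$. By \eqref{damp}, $\mf z\le C(\mf e+\mf z^2)$, with $C$ independent of $T$. For small $\mf e$, continuity gives a global solution with $\mf z\le2C\mf e$. Finally, $\ml F$ is integrable on $(0,\infty)$ and $\ml F'\le C\ml F$, so $\ml F(t)\to0$. \qed

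\subsection{Proof of Theorem~\ref{thm:curved}}\label{sec:curved}
The approximate solution is that of \cite{GX,GMWZ}. We recall its construction to show that it needs no spectral hypothesis, and then check that it is admissible.

\emph{The expansions.} Fix $K=d+7$. Put $\psi^\nu=\sum_{k=0}^K\nu^k\psi_k$ with $\psi_0=\psi$, and let $\xi=x_1-\psi^\nu(t,y)$. In the coordinates $(t,\xi,y)$,
\[
\pa_\alpha=\pa_\alpha'+\sum_k\nu^kN^k_\alpha\,\pa_\xi,\qquad N^0=\nabla(x_1-\psi),\qquad N^k=-\nabla\psi_k\quad(k\ge1).
\]
Here $\pa_1'=0$, and the other $\pa'_\alpha$ are taken at fixed $\xi$. We seek
\[
V^{\rm out}=\sum_{k=0}^K\nu^kV_k(t,\xi,y),\qquad V^{\rm in}=\sum_{k=0}^K\nu^kP_k(t,y,z),\qquad z=\xi/\nu.
\]
The matching condition is that, as $z\to\pm\infty$, $P_k$ is exponentially close, with all derivatives, to
\[
\Pi_k^\pm=\sum_{l=0}^k\frac{z^l}{l!}\,\pa_\xi^lV_{k-l}(t,0^\pm,y).
\]

We take $V_0=V^{(0)}(t,\xi+\psi,y)$ and $P_0(t,y,z)=P\bigl(z/\sqrt{1+|\nabla_y\psi|^2}\bigr)$, where $P$ is the profile of Lemma~\ref{lem:profile} for the shock at $(t,y)$. The strength is continuous and positive, and has a positive limit as $|y|\to\infty$. So the exponential rate of $P_0$ is uniform. The limiting planar profile is an exact solution, so all sources below are $H^\infty$ in $(t,y)$.

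For $k\ge1$, the outer and inner equations have the form
\begin{align}
&\pa'_\alpha\bigl(H^\alpha(V_0)V_k\bigr)+\pa_\xi\bigl(N^0_\alpha H^\alpha(V_0)V_k+N^k_\alpha F^\alpha(V_0)\bigr)=f_k\qquad(\xi\ne0),\label{outer}\\
&\pa_z\bigl(\ml MP_k+N^k_\alpha F^\alpha(P_0)-(N^k_iN^0_j+N^0_iN^k_j)B^{ij}(P_0)\pa_zP_0\bigr)=q_k.\label{inner}
\end{align}
The sources $f_k,q_k$ depend only on terms of lower order, and
\[
\ml MY=N^0_\alpha H^\alpha(P_0)Y-N^0_iN^0_j\bigl(B^{ij}(P_0)\pa_zY+dB^{ij}(P_0)[Y]\,\pa_zP_0\bigr).
\]

Expand the outer equations of order less than $k$ in Taylor series at $\xi=0^\pm$. This shows that the polynomials $\Pi_0^\pm,\dots,\Pi_k^\pm$ satisfy \eqref{inner}, whatever the values of $V_k(t,0^\pm,y)$ and $\psi_k$. Write $P_k=\chi_+\Pi_k^++(1-\chi_+)\Pi_k^-+Y_k$, where $\chi_+(z)$ is a smooth step from $0$ to $1$. Then \eqref{inner} becomes $\pa_z\ml MY_k=\tilde q_k$, with $\tilde q_k$ exponentially decaying. The condition $\int\tilde q_k\,dz=0$ reads
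\begin{equation}\label{RH}
\bigl[N^0_\alpha H^\alpha(V_0)V_k+N^k_\alpha F^\alpha(V_0)\bigr]_{\xi=0^-}^{\xi=0^+}=\mf j_k,
\end{equation}
where $\mf j_k$ depends only on terms of lower order.

\emph{The outer problem.} Equations \eqref{outer} and \eqref{RH} form the linearized inviscid shock front problem for $(V_k,\psi_k)$. We use two results of Majda \cite{Ma1}; see also \cite{BS}. Every Lax shock of an ideal gas is uniformly stable. Around a uniformly stable front, the linearized problem has an $H^\infty$ solution for any $H^\infty$ sources that vanish in the past. We cut off $f_k$ and $\mf j_k$ at negative times, and obtain a solution on $[-2^{-k}T,T]$.

\emph{The inner problem.} It remains to solve $\ml MY_k=\int_{-\infty}^z\tilde q_k$ with $Y_k$ exponentially decaying. The first row of this system is algebraic. Its coefficient of $Y_k^\I$ is a positive multiple of $v\cdot n-\mf s$, where $n$ and $\mf s$ are the local normal and speed. This coefficient does not vanish, because the mass flux through the profile is a nonzero constant. Eliminating $Y_k^\I$ leaves a linear differential equation for $Y_k^\II$.

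At $z=\pm\infty$, the matrix of this equation is $\mathsf b^{-1}\mathsf a_\pm$. Here $\mathsf b$ is symmetric and positive, and $\mathsf a_\pm$ is the Schur complement of the first entry in the symmetric matrix $N^0_\alpha H^\alpha(V^\pm)$. By the Lax inequalities, $\mathsf a_-$ is invertible and $\mathsf a_+$ is negative definite. So the equation is hyperbolic at $-\infty$, and has a decaying solution on $z\le0$. Every solution decays at $+\infty$. We fix $Y_k$ by orthogonality to the kernel of $\ml M$, which is spanned by $\pa_zP_0$. It then depends smoothly on $(t,y)$. This completes the induction.

\emph{Admissibility.} Let $\chi\in C_c^\infty(\R)$ equal $1$ near $0$, and set
\[
V^{\app}=\chi(\xi/\sqrt\nu)\,V^{\rm in}+\bigl(1-\chi(\xi/\sqrt\nu)\bigr)V^{\rm out}.
\]
The outer residual is $O(\nu^{K+1})$, and the inner one is $O((\nu+|\xi|)^K)$. Where $\chi'\ne0$ we have $V^{\rm in}-V^{\rm out}=O(\nu^{(K+1)/2})$. These bounds hold in $H^\infty$ with respect to $(t,y)$, and persist under $\nu\pa_\xi$. Hence
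\[
\sup_t\|R\|_{s,\nu}\le C\nu^{(K-1)/2}=C\nu^{3+d/2}.
\]
Moreover, $V^{\app}=P_0+O(\nu+|\xi|)$, and
\[
\nabla^kV^{\app}=\nu^{-k}(N^0)^{\otimes k}\otimes\pa_z^kP_0+O(\nu^{1-k})\qquad(k\ge1).
\]
The leading term is the $k$th derivative of a planar travelling wave with viscosity $\nu$. By Lemma~\ref{lem:profile}, \eqref{freeze} and the decay of $\pa_zP_0$, the flow $V^{\app}$ is $(M,C_1\delta_0,\nu)$-admissible for small $\nu$. Here $C_1$ depends only on $\ml K$, while $M$ depends on $V^{(0)}$ but not on $\nu$.

For small $\delta_0$, Theorem~\ref{thm:main}, applied in a compact neighborhood of $\ml K$, gives a solution with $|V^{(\nu)}-V^{\app}|\le C\nu$. Finally, $V^{\app}=P_0+(V_0-V^\pm)+O(\nu)$ for $\pm\xi>0$. The function $V_0-V^\pm$ is Lipschitz across $\xi=0$, and $\xi=x_1-\psi-\nu\psi_1+O(\nu^2)$. This proves \eqref{curvedest}. \qed

\section{Shock Formation and Development}
In this section we prove Theorem~\ref{thm:wave}. Section~6.1 derives the profile equations. Section~6.2 bounds the profiles by powers of $1/\kappa$, and Section~6.3 applies Theorem~\ref{thm:main}.

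\subsection{The profile equations}
Let $K=2d+10$. We seek
\[
V^{\app}=\bar V+\sum_{k=1}^K\vep^kV_k(t,x,\phi/\vep),
\]
with $V_k$ periodic in $\theta$, and treat $\kappa=\nu/\vep^2$ as a parameter. Bars denote evaluation at $\bar V$, and $\langle\cdot\rangle$ denotes the mean in $\theta$. Put
\[
\mathsf A=\pa_\alpha\phi\,\bar H^\alpha,\qquad\mathsf Q(Y,Y')=\pa_\alpha\phi\;dH^\alpha(\bar V)[Y]\,Y',\qquad\mathsf B=\pa_i\phi\,\pa_j\phi\,\bar B^{ij}.
\]
By (H2), $\nabla\phi=|\nabla_x\phi|N(\bar V,n)$. So $\mathsf A$ is symmetric with kernel $\R\bar r$.

Substitution into \eqref{sym} gives $\mathsf A\pa_\theta V_1=0$ at order $\vep^0$. At orders $\vep$ and $\vep^k$, $k\ge2$, it gives
\begin{align}
\mathsf A\pa_\theta V_2+\pa_\alpha(\bar H^\alpha V_1)+\tfrac12\pa_\theta\mathsf Q(V_1,V_1)-\kappa\mathsf B\pa_\theta^2V_1&=0,\label{wkb1}\\
\mathsf A\pa_\theta V_{k+1}+\pa_\alpha(\bar H^\alpha V_k)+\pa_\theta\mathsf Q(V_1,V_k)-\kappa\mathsf B\pa_\theta^2V_k&=f_k.\label{wkbk}
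\end{align}
Here $f_k$ is a polynomial in $\kappa$ and in $V_1,\dots,V_{k-1}$ and their derivatives, with smooth coefficients.

Take $V_1=\sigma\bar r$. The product of \eqref{wkb1} with $\bar r$ is \eqref{Burgers}, with
\begin{equation}\label{coef}
b_0=\frac{\bar r\cdot\pa_\alpha(\bar H^\alpha\bar r)}{\bar r\cdot\bar H^0\bar r},\qquad b_1=\frac{\gamma+1}2|\nabla_x\phi|,\qquad b_2=\frac{\bar r\cdot\mathsf B\bar r}{\bar r\cdot\bar H^0\bar r}.
\end{equation}
We have used \eqref{P2} and the group velocity identity $r\cdot H^jr=(v_j+cn_j)\,r\cdot H^0r$. Also $b_2>0$, since $\bar r^\II\ne0$. The mean of $\sigma$ remains zero.

For $k\ge2$, write $V_k=\langle V_k\rangle+\sigma_k\bar r+V_k^\perp$, where $\sigma_k$ and $V_k^\perp$ have mean zero and $V_k^\perp\cdot\bar r=0$. The three parts are determined in turn.
\begin{enumerate}
\item The preceding equation determines $V_k^\perp$, by inversion of $\mathsf A\pa_\theta$.
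\item The mean of \eqref{wkbk} is the symmetric hyperbolic system $\pa_\alpha(\bar H^\alpha\langle V_k\rangle)=\langle f_k\rangle$. We solve it on $\R^d$ with zero data.
\item The product of the oscillating part of \eqref{wkbk} with $\bar r$ is an equation for $\zeta=\sigma_k$ of the form
\begin{equation}\label{linB}
X\zeta+b_0\zeta+b_1\pa_\theta(\sigma\zeta)-\kappa b_2\pa_\theta^2\zeta=f,
\end{equation}
where $f$ is known and has mean zero. We solve it with zero data.
\end{enumerate}
The last two steps are exactly the solvability conditions for $V_{k+1}^\perp$. The oscillating parts are supported on the rays of (H3). The means have compact support by finite speed of propagation. At $t=0$, all derivatives of the $V_k$ are polynomials in $\kappa$. This gives the assertion about $W$.

\subsection{Polynomial bounds}
Call a family of functions of $(t,x,\theta)$, indexed by $\kappa\in(0,1]$, \emph{tempered} if each of its derivatives is $O(\kappa^{-q})$ for some $q$. We require $q$ to depend only on $d$ and on the order of the derivative.

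\begin{lemma}\label{lem:temp}
We have $|\sigma|\le C$ and $\pa_\theta\sigma\le C$, uniformly in $\kappa$. All the profiles $V_k$, $k\le K$, are tempered.
\end{lemma}

\begin{proof}
Label each ray by its initial point, so that $X=\pa_t$ and the label is a parameter. The first two bounds follow from the maximum principle, since the equation for $\pa_\theta\sigma$ has the source $-b_1(\pa_\theta\sigma)^2\le0$.

Let $\zeta$ solve \eqref{linB}. All norms below are taken in $\theta$, on one ray. The equation is in divergence form apart from the bounded coefficient $b_0$, so
\[
\|\zeta(t)\|_{L^1}\le C\|\zeta(0)\|_{L^1}+C\int_0^t\|f\|_{L^1}\,dt'
\]
with $C$ independent of $\kappa$. For each $l\ge0$, the energy estimate and interpolation give
\begin{gather*}
\frac d{dt}\|\zeta\|_{H^l}^2+c_0\kappa\|\pa_\theta\zeta\|_{H^l}^2\le C\kappa^{-1}\|\sigma\zeta\|_{H^l}^2+C\|\zeta\|_{H^l}^2+\|f\|_{H^l}^2,\\
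\|\zeta\|_{H^l}\le a\|\pa_\theta\zeta\|_{H^l}+Ca^{-l-1}\|\zeta\|_{L^1}\qquad(0<a\le1).
\end{gather*}
The same two inequalities hold with $\zeta=\sigma$ and $f=0$, and then $\|\sigma^2\|_{H^l}\le C\|\sigma\|_{H^l}$. Choosing $a$ to be a small multiple of $\kappa$, we bound all $\theta$-derivatives of $\sigma$ by powers of $1/\kappa$. Choosing $a$ to be a small multiple of a higher power of $\kappa$, we do the same for $\zeta$, whenever $f$ and the data are tempered.

A derivative of $\sigma$ or $\zeta$ with respect to the label solves \eqref{linB}, with a source that contains fewer such derivatives. Time derivatives are given by the equations. By induction, $\sigma$ is tempered, and \eqref{linB} preserves temperedness. The inversion of $\mathsf A\pa_\theta$ and the system for the means do not involve $\kappa$, and lose a number of derivatives that depends only on $d$. The lemma follows by induction on $k$.
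\end{proof}

\subsection{Proof of Theorem~\ref{thm:wave}}
By Lemma~\ref{lem:temp}, there is $q=q(d)\ge1$ such that, whenever $\vep\kappa^{-q}\le1$,
\begin{gather*}
\|R\|_{s,\nu}\le C\vep^K\kappa^{-q},\qquad|V^{\app}-\bar V-\vep\sigma\bar r|\le C\vep^2\kappa^{-q},\\
|\nabla^kV^{\app}|\le C\vep^{1-k}\kappa^{-q}\qquad(1\le k\le s+2),\\
\nabla V^{\app}=\pa_\theta\sigma\,|\nabla_x\phi|\;N(\bar V,n)\otimes\bar r+O(1).
\end{gather*}
Choose $\omega=1/(2q)$, so that $\vep\kappa^{-q}\le\vep^{1/2}$ and $\nu\ge\vep^3$.

Since $\pa_\theta\sigma\le C$, the last formula gives $\dist(\nabla V^{\app},\ml C(\bar V))\le C$. By \eqref{freeze}, replacing $\bar V$ by $V^{\app}$ costs at most $C\vep\kappa^{-q}$. Also
\[
\nu^k|\nabla^kV^{\app}|+\nu|\nabla^2V^{\app}|\le C\vep^{1/2}\qquad(1\le k\le s+2).
\]
So $V^{\app}$ is $(M,\eta,\nu)$-admissible for small $\vep$, with $M$ independent of $\vep$ and $\kappa$. Its residual satisfies
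\[
\|R\|_{s,\nu}\le C\vep^{2d+9}\le c_0\nu^{2+d/2}.
\]
Theorem~\ref{thm:main}, with $V_{\rm in}=V^{\app}(0)$, gives $|V^{(\nu)}-V^{\app}|\le C\nu\le C\vep^2$. This proves \eqref{waveest}. \qed

\section{Uniqueness and Selection}
In this section we prove Theorem~\ref{thm:uniq}. We apply the inviscid form of the adjoint estimate, with coefficients averaged between the two solutions.

\emph{Mollification.} Write $\bar{\ml C}=\ml C(\bar V)$ and $\ell=\ell_{\bar V}$. By \eqref{mass}, every matrix $\Xi$ satisfies $|\Xi|\le C_1\ell(\Xi)+C\dist(\Xi,\bar{\ml C})$ for a fixed $C_1$. Using \eqref{freeze} and the smallness of $\eta$, we see that both solutions satisfy
\begin{equation}\label{convex}
\dist(\nabla V,\bar{\ml C})-C_2\eta\,\ell(\nabla V)\le2M.
\end{equation}
The left side is a convex, positively homogeneous function of $\nabla V$. So \eqref{convex} is preserved by mollification and by convex combination.

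Let $V_\epsilon,V'_\epsilon$ be space-time mollifications that average over later times, and put $V_a=(1-a)V_\epsilon+aV_\epsilon'$ for $0\le a\le1$. Then
\begin{equation}\label{Va}
\dist(\nabla V_a,\bar{\ml C})\le2M+C\eta|\nabla V_a|.
\end{equation}

\emph{The adjoint problem.} Define
\[
H_\epsilon^\alpha=\int_0^1H^\alpha(V_a)\,da,\qquad p_\epsilon=\int_0^1p(V_a)\,da,\qquad m_\epsilon=\int_0^1|\nabla V_a|\,da.
\]
Fix $t_1<T$ and $g_1\in C_c^\infty(\R^d)$. Let $g$ solve the symmetric hyperbolic system $H_\epsilon^\alpha\pa_\alpha g=0$ with $g(t_1)=g_1$. Its support lies in a backward cone that is independent of $\epsilon$. Put $G=\nabla g$ and $\ml E=\int e^{Ap_\epsilon}G_\beta\cdot H^0_\epsilon G_\beta$.

We repeat the computation in Proposition~\ref{prop:adj}, and freeze the undifferentiated coefficients at $\bar V$. This gives
\[
\frac{d\ml E}{dt}\ge\int e^{Ap_\epsilon}\Bigl(\int_0^1Q(\bar V,\nabla V_a;G)\,da-C\eta\,m_\epsilon|G|^2\Bigr)dx.
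\]
The equation for $g$ implies $|H^\alpha(\bar V)G_\alpha|\le C\eta|G|$. By \eqref{Va} and Proposition~\ref{prop:alg}, $\ml E'\ge-CM\ml E$ for small $\eta$. Hence, uniformly in $\epsilon$,
\begin{equation}\label{gbound}
\sup_{0\le t\le t_1}\|\nabla g(t)\|_{L^2}\le Ce^{CMt_1}\|\nabla_xg_1\|_{L^2}.
\end{equation}

\emph{Duality.} Let $H_0^\alpha$ be defined like $H_\epsilon^\alpha$, but without mollification. Then $F^\alpha(V)-F^\alpha(V')=H_0^\alpha(V-V')$. Testing the two equations with $g$ gives
\begin{align*}
\langle u-u',g\rangle\Big|_{t=0}^{t=t_1}={}&\int_0^{t_1}\!\!\int(V-V')\cdot(H_0^\alpha-H_\epsilon^\alpha)\pa_\alpha g\\
&-\int_0^{t_1}\!\!\int\bigl(\nu B^{ij}(V)\pa_jV-\nu'B^{ij}(V')\pa_jV'\bigr)\cdot\pa_ig.
\end{align*}
As $\epsilon\to0$, we have $H_\epsilon^\alpha\to H_0^\alpha$ in $L^2_{\rm loc}$. So the first integral tends to zero by \eqref{gbound}.

For the second, use the balance of entropy relative to $\bar V$. If $\nu>0$, it gives
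\[
\nu\int_0^{t_1}\!\!\int\pa_iV\cdot B^{ij}(V)\pa_jV\le C\|u(0)-\bar u\|_{L^2}^2.
\]
Freeze $B^{ij}$ at $\bar V$, and use \eqref{Btilde} and Plancherel's theorem. We get
\[
\nu\int_0^{t_1}\|\nabla_xV^\II\|_{L^2}^2\,dt\le C\|u(0)-\bar u\|_{L^2}^2.
\]
The viscous flux is therefore bounded in $L^1(0,t_1;L^2)$ by $C\sqrt{\nu t_1}\,\|u(0)-\bar u\|_{L^2}$. The same holds for $V'$. Taking the supremum over $\|\nabla_xg_1\|_{L^2}\le1$ proves \eqref{uniqest}, and with it (i).

In the setting of (ii), \eqref{uniqest} shows that the family is Cauchy in $\dot H^{-1}$, with rate $\sqrt\nu$. By \eqref{convex}, $|\nabla V|\le CM+C\ell(\nabla V)$, and $\ell(\nabla V)$ is the space-time divergence of a bounded field. Integration against a cutoff gives a uniform bound in $BV_{\rm loc}$. The family thus converges in $L^1_{\rm loc}$, and its limit satisfies the Euler equations and the entropy inequality. \qed

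\end{document}
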